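\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ques}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
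\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Surfaces with no universal zero-cycle]{Surfaces with prescribed Albanese curve, torsion-free cohomology and no universal zero-cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{primary 14C25, 14C30, secondary 14J27, 14G20}
\keywords{algebraic cycles, Hodge--Tate map, integral Hodge conjecture}

\begin{abstract}
We give an obstruction to the existence of a universal $0$-cycle in terms of non-archimedean norms of $1$-forms. It requires no genericity assumption. For every complex elliptic curve $E$ we obtain surfaces with Albanese variety $E$, representable $\CH_0$-group and torsion-free integral cohomology, on which the obstruction to a universal $0$-cycle has any prescribed order. Away from finitely many primes depending only on $E$, we determine which surfaces with these three properties admit a universal $0$-cycle. In characteristic $p$ we construct surfaces with representable $\CH_0$-group and no universal $0$-cycle for every elliptic curve, except for ordinary curves when the ground field is $\overline{\F}_p$.
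\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $d$ over an algebraically closed field $k$, with Abel--Jacobi map
\[
\alpha_X\colon \CH_0(X)_{\hom}\longrightarrow\Alb(X).
\]
One calls $\CH_0(X)$ \emph{representable} if $\alpha_X$ is bijective over every algebraically closed extension of $k$. A cycle $\Gamma\in\CH^d(\Alb(X)\times X)$ induces the endomorphism
\[
\psi_\Gamma\colon\Alb(X)\longrightarrow\Alb(X),\qquad a\longmapsto\alpha_X\bigl(\Gamma_*([a]-[0])\bigr).
\]
We write $I(X)$ for the group of all the $\psi_\Gamma$. It contains a positive integer \cite[\S2]{Voi}, and we denote the least one by $\nu(X)$.

\begin{definition}[{\cite[Definition 1.1]{Voi}}]
The variety $X$ admits a \emph{universal $0$-cycle} if $\nu(X)=1$.
\end{definition}

Colliot-Th\'el\`ene \cite[Question 3.6]{CT} asked whether this can fail when $\CH_0(X)$ is representable. Voisin \cite{Voi} found a threefold for which it does, using work of Benoist and Ottem \cite{BO}. For a complex surface, failure is possible only if the Albanese variety is an elliptic curve $E$. Alexandrou \cite[Theorem 1.3]{Ale} constructed such a surface whenever $\End(E)$ is $\Z$ or the maximal order of $\Q(\sqrt{-c})$ with $c\in\{1,2,3,11,19,43,67,163\}$. His surfaces are bielliptic of type $2$, arise as generic fibres of degenerations, and have $\nu=2$. The examples of both authors have torsion in their integral cohomology, and Voisin asks in the introduction of \cite{Voi} whether this can be avoided.

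\begin{ques}
Which elliptic curves, and which values of $\nu$, occur for surfaces with representable $\CH_0$-group and torsion-free cohomology? Which of these surfaces admit a universal $0$-cycle?
\end{ques}

Our main result settles the first part.

\begin{theorem}\label{thm:main}
Let $E$ be any elliptic curve over $\C$ and let $n\ge1$. There is a smooth projective surface $S$, defined over the algebraic closure of $\Q(j(E))$, such that
\begin{enumerate}
\item $\Alb(S)\cong E$ and $\CH_0(S)$ is representable;
\item $H^*(S,\Z)$ is torsion-free;
\item $\nu(S)=n$. In particular, $S$ admits no universal $0$-cycle if $n>1$.
\end{enumerate}
For $n=3$ one can take $S$ to be a bielliptic surface of type $6$.
\end{theorem}

When $n$ is an odd prime, $S$ is a quotient of the product of $E$ with the Fermat curve of degree $n$. No parameter is chosen generically.

For the second part, let $\phi_S\colon S\to E$ be the Albanese fibration. There are two evident sources of elements of $I(S)$. One is the \emph{index} $\ind(S)$, the greatest common divisor of the degrees of the multisections of $\phi_S$; see \cite[\S2.2]{Voi}. The other is the ideal $J(S)$ generated by the endomorphisms of $E$ that lift to morphisms $E\to S$; see \cite[Example 5.2]{Ale}. Outside finitely many primes, these account for all universal $0$-cycles.

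\begin{theorem}\label{thm:criterion}
For every complex elliptic curve $E$ there is a finite set of primes $\Sigma(E)$ with the following property. Let $S$ be any smooth projective surface with Albanese variety $E$, representable $\CH_0$-group and torsion-free cohomology. Let $p\notin\Sigma(E)$ be a prime dividing $\ind(S)$. Then
\[
p\nmid\nu(S)\quad\Longleftrightarrow\quad J(S)+p\End(E)=\End(E),
\]
and these conditions can hold only if $E$ has complex multiplication and $p$ splits in $\End(E)$. If $E$ has complex multiplication, one can take $\Sigma(E)$ to consist of $2$, $3$ and the primes dividing the conductor of $\End(E)$.
\end{theorem}

Thus, if $\ind(S)$ has no prime factor in $\Sigma(E)$, then $S$ admits a universal $0$-cycle if and only if $J(S)$ and $\ind(S)$ generate the unit ideal. Without complex multiplication this means $\ind(S)=1$. The next result allows torsion and involves all primes.

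\begin{theorem}\label{thm:bound}
Let $E$ be a complex elliptic curve with $\End(E)=\Z$, and let $m\ge2$. There is an integer $c(E,m)\geq 1$ such that
\[
\nu(S)\ \big|\ \ind(S)\ \big|\ c(E,m)\,\nu(S)^m
\]
for every smooth projective surface $S$ with Albanese variety $E$ and representable $\CH_0$-group for which $\phi_S$ has no multiple fibre and $H_1(S,\Z)$ is generated by $m$ elements.
\end{theorem}

One might hope that $\nu(S)=\ind(S)$ whenever $\End(E)=\Z$. This is false for every such $E$, and the set $\Sigma(E)$ cannot be omitted from Theorem \ref{thm:criterion}.

\begin{theorem}\label{thm:sharp}
The following surfaces of index $2$ admit a universal $0$-cycle.
\begin{enumerate}
\item For every complex elliptic curve $E$, a set of members, dense in the Euclidean topology, of a one-parameter family of bielliptic surfaces of type $2$ with Albanese variety $E$.
\item A bielliptic surface of type $4$, with torsion-free cohomology, whose Albanese variety has no complex multiplication.
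\end{enumerate}
\end{theorem}

The obstruction also works in positive characteristic.

\begin{theorem}\label{thm:fields}
Let $E$ be an elliptic curve over an algebraically closed field $k$. If $k=\overline{\F}_p$, assume that $E$ is supersingular. Then there is a smooth projective surface over $k$ with Albanese variety $E$, representable $\CH_0$-group and no universal $0$-cycle.
\end{theorem}

Over $\overline{\F}_p$ the Tate conjecture implies that $\nu(S)$ is a power of $p$; see \cite[Remark 5.6]{Ale}. We do not decide the case of ordinary curves over $\overline{\F}_p$, nor do we give a criterion at the primes of $\Sigma(E)$.

As in \cite{Voi,Ale}, there is a consequence for the integral Hodge conjecture.

\begin{corollary}\label{cor:hodge}
For every complex elliptic curve $E$ and every $n\ge2$, there is a surface $S$ such that $E\times S$ has torsion-free cohomology and carries an integral Hodge class of degree $4$ whose order modulo algebraic classes is exactly $n$. For $n=3$ one can arrange that $3K_{E\times S}=0$.
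\end{corollary}

The idea of the proofs is the following. To show that $p$ divides $\nu(S)$, we reduce modulo the same prime $p$. We do not construct a model of $S$, as in \cite[\S3]{Ale}, but only models of the curves mapping to $S$. We show that the invariant differential of $E$ becomes $p$-adically small on every such curve, and that this bounds all elements of $I(S)$.

The study of classes with $\Z/p$-coefficients by differential forms in characteristic $p$ goes back to Bloch and Esnault \cite{BE}, and was applied to the integral Hodge conjecture by Diaz \cite{Dia}. For specialization to characteristic $p$ in this context, see also \cite{Tot} and \cite[Example 5.5]{Ale}. Our norms are special cases of the K\"ahler seminorms of \cite{Tem}.

Section \ref{sec:prelim} collects the background, and \S\ref{sec:obstruction} sets up the obstruction. In \S\ref{sec:estimate} we estimate it on quotients of products of curves. The results above are proved in \S\ref{sec:main}.

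\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Curves and surfaces are smooth, projective and connected. A complex elliptic curve is written $E=\C/\Lambda$. We regard $\End(E)$ as a subring of $\C$ and put $\Lambda_p=\Lambda\otimes\Z_p$.

A \emph{$p$-adic place} is a field isomorphism $\C\cong\overline{\Q}_p$. We give $\Lambda\otimes\C_p$ the maximum norm with respect to a basis of $\Lambda$. The formula
\[
\dist(x,y)=\frac{|x\wedge y|}{|x|\,|y|}
\]
defines an ultrametric on the set of lines in $\Lambda\otimes\C_p$. It is bounded by $1$, and equals $1$ exactly when the two lines have different reductions.

\subsection{Correspondences}
Let $S$ be a surface whose Albanese variety is an elliptic curve $E$. A \emph{test curve} is a curve $Z$ with morphisms $g\colon Z\to E$ and $u\colon Z\to S$ such that $g$ and $f=\phi_S\circ u$ are non-constant.

\begin{lemma}\label{lem:basic}
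\begin{enumerate}
\item The group $I(S)$ is generated by the endomorphisms $f_*g^*$ attached to test curves. It is a right ideal containing $J(S)$ and $\ind(S)$.
\item Let $S'\to S$ be a morphism over $E$, generically finite of degree $e$, between surfaces with Albanese variety $E$. Then $eI(S)\subset I(S')\subset I(S)$. Hence $\nu(S)\mid\nu(S')\mid e\,\nu(S)$.
\item The group $I(S)$ is unchanged by extension of algebraically closed fields.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), normalize the components of a $1$-cycle on $E\times S$. Those on which $f$ or $g$ is constant act by zero. Taking $g=f$ gives $\deg f$, and taking $Z=E$ with $g$ the identity gives the generators of $J(S)$. Pulling a cycle back by an endomorphism of $E$ shows that $I(S)$ is a right ideal. Push-forward and pull-back of cycles give (2). For (3), spread a cycle out over a $k$-variety and restrict it to a general $k$-point. The induced endomorphism is constant by rigidity.
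\end{proof}

The next lemma is standard; compare \cite{BKL}.

\begin{lemma}\label{lem:rep}
Let a finite group $G$ act faithfully by translations on an elliptic curve $A$, and on a curve $D$ with $D/G\cong\PP^1$. Put $E=A/G$ and $Y=(A\times D)/G$. Let $S=Y$, or more generally let $S\to Y$ be a dominant morphism of surfaces such that $k(S)/k(Y)$ is purely inseparable and $k(E)$ is algebraically closed in $k(S)$. Then $\Alb(S)=E$ and $\CH_0(S)$ is representable.
\end{lemma}

\begin{proof}
Work over any algebraically closed extension of $k$. The surjection $\CH_0(A)_\Q\otimes\CH_0(D)_\Q\to\CH_0(Y)_\Q$ factors through the $G$-coinvariants. As $G$ acts trivially on $\CH_0(A)_\Q$, these are $\CH_0(A)_\Q\otimes\CH_0(\PP^1)_\Q=\CH_0(E)_\Q$. So $\CH_0(Y)_\Q\to\CH_0(E)_\Q$ is injective. The map $\CH_0(S)_\Q\to\CH_0(Y)_\Q$ is also injective, since its composite with pull-back is multiplication by the degree.

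It follows that $\Alb(S)\to E$ is an isogeny. It is an isomorphism because $k(E)$ is algebraically closed in $k(S)$. Finally, the kernel of $\alpha_S$ is torsion, so it vanishes by the theorem of Rojtman and Milne that this kernel is torsion-free \cite{Roj,Mil}.
\end{proof}

\subsection{Complex surfaces with $p_g=0$ and $q=1$}\label{subsec:structure}
Let $S$ be a complex surface with representable $\CH_0$-group and Albanese variety $E$. Then $p_g(S)=0$ by Mumford's theorem. The objects $I(S)$, $J(S)$, $\ind(S)$, $\pi_1(S)$ and the multiplicities of the fibres of $\phi_S$ are birational invariants. Moreover, $H^*(S,\Z)$ is torsion-free if and only if $H_1(S,\Z)$ is. We may therefore take $S$ minimal.

If $S$ is ruled, then $\ind(S)=1$. Otherwise, by \cite[Theorem VI.13]{Bea}, $S=(C\times D)/G$, where the finite group $G$ acts faithfully on the curves $C,D$ and freely on their product, $C/G=E$, $D/G=\PP^1$, and one of the following holds.
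\begin{itemize}
\item[(I)] $C$ is elliptic and $G$ acts on it by translations.
\item[(II)] $D$ is elliptic and $C\to E$ is ramified. Then $\phi_S$ has a multiple fibre.
\end{itemize}
It is convenient to allow $D$ to be rational in class (I).

In class (I), write $C=\C/\Lambda'$ and $G=\Lambda/\Lambda'$, and let $t\colon S\to\PP^1$ be the second projection. The $G$-torsor $C\times D\to S$ is pulled back from $C\to E$. Away from the branch points it is also pulled back from $D\to\PP^1$. The local monodromies of $D\to\PP^1$ generate $G$ and have sum zero. The reduced fibre of $t$ over a branch point $t_i$ is $\C/\Lambda^{(i)}$, where $\Lambda^{(i)}/\Lambda'$ is generated by the monodromy at $t_i$.

Let $N_S$ be the largest integer with $\Lambda'\subset N_S\Lambda$. It equals $|G|/\exp(G)$, the greatest common divisor of the degrees over $E$ of the reduced fibres of $t$. Hence
\begin{equation}\label{eq:index}
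\nu(S)\ \big|\ \ind(S)\ \big|\ N_S.
\end{equation}

\begin{lemma}\label{lem:torsion}
Let $r_p$, respectively $s_p$, be the number of branch points of $D\to\PP^1$, respectively $C\to E$, whose order is divisible by $p$. Then
\[
\dim H_1(S,\F_p)\ge\max(r_p-1,\ s_p+1).
\]
In class \textup{(I)}, the group $H_1(S,\Z)$ is torsion-free if and only if $G$ is the abelianization of the orbifold fundamental group of $D/G$.
\end{lemma}

\begin{proof}
We have $\pi_1(S)=\Pi_C\times_G\Pi_D$, where $\Pi_C,\Pi_D$ are the orbifold fundamental groups of $C/G$ and $D/G$. This group surjects onto both factors, and their usual presentations give the inequality. In class (I), $\Pi_C=\Lambda$ is abelian, so the commutator subgroup of $\pi_1(S)$ is $0\times[\Pi_D,\Pi_D]$. Thus $H_1(S,\Z)=\Lambda\times_G\Pi_D^{\rm ab}$. Its torsion subgroup is the kernel of $\Pi_D^{\rm ab}\to G$.
\end{proof}

\begin{example}\label{ex:fermat}
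Fix a basis $g_0,g_1$ of $\Lambda$ and integers $a,b\ge1$. Let $\Lambda'=\langle ag_0,bg_1\rangle$, and let $D$ be the smooth model of $x^a+y^b=1$. Let $g_0$ multiply $x$ by $e^{2\pi i/a}$, and let $g_1$ multiply $y$ by $e^{2\pi i/b}$. Denote the resulting surface of class (I) by $S_{a,b}$.

The local monodromies of $t=x^a$ at $0,1,\infty$ are $g_0$, $g_1$ and $-g_0-g_1$. So $\Pi_D^{\rm ab}=G$. By Lemmas \ref{lem:rep} and \ref{lem:torsion}, $S_{a,b}$ has properties (1) and (2) of Theorem \ref{thm:main}. It is defined over the algebraic closure of $\Q(j(E))$, and $N_{S_{a,b}}=\gcd(a,b)$. If $a\mid a'$ and $b\mid b'$, there is a morphism $S_{a',b'}\to S_{a,b}$ over $E$ of degree $a'b'/ab$.

The surfaces $S_{4,2}$ and $S_{3,3}$ are bielliptic of types $4$ and $6$. Bielliptic surfaces of types $2$, $4$ and $6$ have index $2$, $2$ and $3$; see \cite[Table 2]{Ale}.
\end{example}

\section{A non-archimedean obstruction to a universal 0-cycle}\label{sec:obstruction}

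\subsection{Norms of 1-forms}
Let $K$ be an algebraic closure of a complete discretely valued field, with valuation ring $\cO$. A curve $Z$ over $K$ has semistable models over the valuation rings of finite subextensions, and we regard them as models over $\cO$. A \emph{divisorial point} of $Z$ is a generic point $z$ of the special fibre of such a model.

The model is smooth at $z$. So its local ring $\cO_z$ is the valuation ring of an absolute value $|\cdot|_z$ on $K(Z)$ with value group $|K^*|$. The module $\Omega^1_{\cO_z/\cO}$ is free of rank one, and is the unit ball of a norm $|\cdot|_z$ on rational $1$-forms. Every $h\in K(Z)^*$ is a constant times a unit of $\cO_z$. Therefore
\begin{equation}\label{eq:dlog}
|dh|_z\le|h|_z,
\end{equation}
with equality if and only if the reduction of this unit has non-zero differential. In particular, $d$ extends to the completion $L_z$ of $K(Z)$. We write $\alpha\equiv\beta\bmod N$ if $|\alpha-\beta|_z\le|N|$.

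For an elliptic curve $E$ over $K$, choose a Weierstrass model $\cE$ with smooth or nodal special fibre. Let $\omega$ be its invariant differential and $z_E$ its divisorial point. For $\psi\in\End(E)$, let $|\psi|$ be the absolute value of the scalar $\psi^*\omega/\omega$.

Suppose that $\cE$ is smooth. Then a morphism $f\colon Z\to E$ extends to $\Spec\cO_z\to\cE$, so $|f^*\omega|_z\le1$. If $z$ maps to a closed point, then $f^*\omega$ reduces to zero. Otherwise $z$ maps to $z_E$. Hence
\begin{equation}\label{eq:isometry}
|f^*\omega|_z=1\quad\Longrightarrow\quad|f^*\beta|_z=|\beta|_{z_E}\ \text{ for all rational $1$-forms $\beta$ on $E$.}
\end{equation}

The obstruction is the following inequality, valid for either type of reduction.

\begin{theorem}\label{thm:obstruction}
Let $f,g\colon Z\to E$ be non-constant morphisms over $K$. There is a divisorial point $z$ of $Z$ with
\[
|f_*g^*|\le|f^*\omega|_z.
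\]
\end{theorem}

\begin{proof}
After a finite extension, any model of a curve is dominated by a semistable one \cite{Liu}. So $g$ extends to a morphism $\cZ\to\cE$ from a semistable model $\cZ$ of $Z$. Let $\eta\in H^1(\cE,\cO_\cE)$ be the generator dual to $\omega$. The tangent map of $f_*g^*\colon\Pic^0(E)\to\Pic^0(Z)=\Alb(Z)\to E$ is the composite
\[
H^1(E,\cO_E)\xrightarrow{\ g^*\ }H^1(Z,\cO_Z)=H^0(Z,\Omega^1_Z)^\vee\xrightarrow{\ (f^*)^\vee\ }H^0(E,\Omega^1_E)^\vee .
\]
Thus $|f_*g^*|=|\langle f^*\omega,g^*\eta\rangle|$, where the bracket denotes Serre duality.

Let $c\in K^*$ satisfy $|c|\ge|f^*\omega|_z$ at each of the finitely many generic points $z$ of the special fibre of $\cZ$. Then $c^{-1}f^*\omega$ is a section of the dualizing line bundle of $\cZ/\cO$ in codimension one. By normality it is a global section. Since $g^*\eta\in H^1(\cZ,\cO_\cZ)$, duality over $\cO$ gives $\langle c^{-1}f^*\omega,g^*\eta\rangle\in\cO$. Hence $|f_*g^*|\le|c|$.
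\end{proof}

\subsection{The Hodge--Tate vector}
Let $E=\C/\Lambda$, and fix a $p$-adic place, so that $K=\C$. Let $N$ be a power of $p$ and $\chi\in\Hom(\Lambda,\Z_p)$. The character $\exp(2\pi i\chi/N)$ of $\Lambda$ defines a $\mu_N$-torsor on $E$. Its pull-back by a morphism $f\colon Z\to E$ is generically the torsor of $N$-th roots of a function $h_{\chi,N}(f)$, unique up to $N$-th powers. By \eqref{eq:dlog}, the form $\dlog h_{\chi,N}(f)$ is well defined modulo $N$.

The next proposition is a form of the classical description of the Hodge--Tate map; see \cite{Col}, and \cite{Far} for general bounds like the one in (1). We prove the version that we need.

\begin{proposition}\label{prop:HT}
There is a unique $\xi\in\Lambda\otimes\cO_{\C_p}$ such that
\begin{equation}\label{eq:HT}
\dlog h_{\chi,N}(f)\equiv\chi(\xi)\,f^*\omega\mod N
\end{equation}
for all $\chi$, $N$ and $f\colon Z\to E$, at every divisorial point of $Z$. It has the following properties.
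\begin{enumerate}
\item If the reduction of $E$ is supersingular, then $|p|^{p/(p^2-1)}\le|\xi|<1$. Otherwise $|\xi|=1$.
\item For $\psi\in\End(E)\subset\C$, the vector $\xi$ is an eigenvector of $\psi$ with eigenvalue $\psi$.
\item Let $E$ be defined over $k_0\subset\C$, and let $\sigma\in\Aut(\C/k_0)$ act on $T_pE=\Lambda_p$ by $\rho(\sigma)$. Composing the place with $\sigma$ replaces the line spanned by $\xi$ by its image under $\rho(\sigma)^{-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Uniqueness follows by taking $f$ to be the identity, and (2) by taking $f=\psi$. In (3), the curve over $\overline{\Q}_p$ is unchanged. Only the identification of its Tate module with $\Lambda_p$ and the choice of roots of unity change, so (3) also follows from uniqueness.

Suppose first that $E$ is a Tate curve $\mathbb G_m/q^\Z$. We may take $\omega$ to correspond to the logarithmic differential on $\mathbb G_m$. Since $E(L_z)=L_z^*/q^\Z$ by \cite{Tat}, the point $f$ is the class of some $w\in L_z^*$, and $f^*\omega=\dlog w$. The $E[N]$-torsor of $N$-division points of $f$ is induced from the $\mu_N$-torsor of $N$-th roots of $w$. So \eqref{eq:HT} holds for a generator $\xi$ of $T_p\mathbb G_m\subset\Lambda_p$, and $|\xi|=1$.

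Suppose now that $\cE$ is smooth. The torsor attached to $(\chi,N)$ is given by a line bundle with a trivialization of its $N$-th power. After scaling, both extend to $\cE$. Thus the torsor is locally given by units on $\cE$ whose ratios are $N$-th powers of units. Their logarithmic differentials glue to a section of $\Omega^1_{\cE/\cO}/N$, which we write as $c_N(\chi)\omega$ with $c_N(\chi)\in\cO/N$. The $c_N(\chi)$ are additive in $\chi$ and compatible as $N$ varies, so they define $\xi$. Pulling back by $\Spec\cO_z\to\cE$ gives \eqref{eq:HT}.

It remains to prove (1) in this case. The non-trivial $\mu_p$-torsors are given by the functions $h$ with divisor $p(P)-p(0)$, where $0\ne P\in E[p]$. Scale $h$ so that $|h|_{z_E}=1$. If $P$ has non-zero reduction, then the reduction of $h$ is not a $p$-th power, so $|\dlog h|_{z_E}=1$. This settles the ordinary case. In the supersingular case every such $h$ has constant reduction, so $|\xi|<1$.

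For the lower bound, let $s=-x/y$ be the parameter of the formal group. The series $[p](s)=ps+\cdots$ has Weierstrass degree $p^2$, so $\prod_{P\ne0}|s(P)|=|p|$. Choose $P$ such that $a=s(P)$ satisfies $|a|\ge|p|^{1/(p^2-1)}$. Then $|a|^p>|p|$, and
\[
h=(1-a/s)^p\,U(s),\qquad U\in\cO[[s]]^*.
\]
The polar part of $h$ is therefore divisible by $a^p$, and its leading coefficient is $a^p$ times a unit. Subtracting multiples of the monomials $x^iy^j$ with poles of order $p,\dots,2$, we find that $h=\text{const}+a^ph_1$. Here $h_1\in\cO[x,y]$ reduces to a function with a single pole, of order exactly $p$. Such a function on an elliptic curve is not a $p$-th power. Hence $|\dlog h|_{z_E}=|a|^p>|p|$, and \eqref{eq:HT} gives $|\xi|\ge|a|^p$.
\end{proof}

\section{An estimate for quotients of products of curves}\label{sec:estimate}

Fix a $p$-adic place. Let $S$ be a surface of class (I), and let $N>1$ be a power of $p$ dividing $N_S$. Let $t_1,\dots,t_r$ be the branch points whose monodromy has non-zero image in $\Lambda/N\Lambda$. Lift these images to vectors $g_1,\dots,g_r\in\Lambda$ with sum zero. They generate $\Lambda/N\Lambda$, so $3\le r\le r_p$. Put
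\[
\varepsilon=\min\Bigl\{\dist\Bigl(\sum_{i\in I}g_i,\ \xi\Bigr)\ :\ I\subset\{1,\dots,r\},\ \sum_{i\in I}g_i\ne0\Bigr\}.
\]

\begin{theorem}\label{thm:estimate}
Every $\psi\in I(S)$ satisfies
\[
\varepsilon\,\bigl(|\xi|\,|\psi|\bigr)^{r-1}\le|N|.
\]
\end{theorem}

The bound does not depend on the position of the branch points. This uniformity comes from the next lemma. By a disc we mean a set $B=\{x:|x-t_j|<\rho_B\}$ with $0<\rho_B\le1$.

\begin{lemma}\label{lem:gauss}
Let $t_1,\dots,t_r\in\cO$ be distinct and $a_1,\dots,a_r\in\C_p$. Let $\|a\|$ be the Gauss norm of $\sum a_i/(t-t_i)$, and put $a(B)=\sum_{t_i\in B}a_i$. Then
\[
\sup_B|a(B)|\,\rho_B^{\,r-1}\ \le\ \|a\|\ \le\ \sup_B|a(B)|\,\rho_B .
\]
\end{lemma}

\begin{proof}
Call the right-hand side $M$. We prove the upper bound by induction on $r$, the case $r=1$ being clear. Choose $i\ne j$ with $\rho=|t_i-t_j|$ minimal. A disc of radius $\rho$ contains only one of the points, so $\rho\max_l|a_l|\le M$. Remove $t_i$ and replace $a_j$ by $a_i+a_j$. This changes the rational function by a term of Gauss norm $|a_i|\rho\le M$. Discs of radius greater than $\rho$ keep their value $a(B)$, and the others contribute at most $\rho\max_l|a_l|$ to the new supremum. The induction hypothesis now gives $\|a\|\le M$.

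For the lower bound, write $\sum a_i/(t-t_i)=Q(t)/\prod(t-t_i)$. The polynomial $Q$ has Gauss norm $\|a\|$. Expanding in powers of $1/t$ gives $|\sum_ia_it_i^l|\le\|a\|$ for all $l\ge0$.

Fix a disc $B$. The divided difference of its indicator function at any $l+1$ of the points has absolute value at most $\rho_B^{-l}$. Indeed, for $l\ge1$ it vanishes if all or none of these points lie in $B$. Otherwise one applies the recursion for divided differences to a point inside and a point outside, whose distance is at least $\rho_B$. Newton's interpolation formula therefore gives a polynomial $P$ of Gauss norm at most $\rho_B^{1-r}$ that agrees with the indicator function at every $t_i$. Then $|a(B)|=|\sum a_iP(t_i)|\le\rho_B^{1-r}\|a\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:estimate}]
Let $z$ be a divisorial point of a test curve $Z$, and put $\alpha=f^*\omega$. By Lemma \ref{lem:basic} and Theorem \ref{thm:obstruction}, it suffices to show that
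\begin{equation}\label{eq:goal}
\varepsilon\,(|\xi|\,|\alpha|_z)^{r-1}\le|N|.
\end{equation}
Note that $|\xi|\,|\alpha|_z\le1$ by \eqref{eq:dlog} and \eqref{eq:HT}.

Suppose first that $Z$ maps to a fibre of $t$. Then $f_*H_1(Z,\Z)\subset\Z g_i+N\Lambda$ for some $i$. Let $\chi\colon\Lambda\to\Z$ be a surjection with $\chi(g_i)=0$. The corresponding torsor is trivial on $Z$, so $|\chi(\xi)|\,|\alpha|_z\le|N|$. Since $|\chi(\xi)|=\dist(g_i,\xi)\,|\xi|\ge\varepsilon|\xi|$, this implies \eqref{eq:goal}.

Suppose now that $Z$ dominates $\PP^1$. The residue field of $\C(t)\subset\C(Z)$ is transcendental over that of $\C$. The group $\C(t)^*$ is generated by constants and linear polynomials, so some linear polynomial of absolute value $1$ has transcendental reduction. Take it as the coordinate $t$. Then $|\cdot|_z$ restricts to the Gauss norm. After a further change of coordinate in $\mathrm{PGL}_2(\cO)$, all the $t_i$ lie in $\cO$.

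The two descriptions of the torsor $C\times D\to S$ in \S\ref{subsec:structure} show that we may take $h_{\chi,N}(f)=\prod(t-t_i)^{\chi(g_i)}$ for $\chi\in\Hom(\Lambda,\Z)$. Hence \eqref{eq:HT} reads
\begin{equation}\label{eq:theta}
\theta:=\sum_ig_i\otimes\frac{dt}{t-t_i}\ \equiv\ \xi\otimes\alpha\mod N .
\end{equation}
Let $\ell$ be a linear form of norm $1$ on $\Lambda\otimes\C_p$ with $\ell(\xi)=0$. Then $|\ell(\theta)|_z\le|N|$. Also $|\ell(x)|=\dist(x,\xi)\,|x|$ for $x\neq 0$. Writing $g(B)=\sum_{t_i\in B}g_i$, we get $|\ell(g(B))|\ge\varepsilon|g(B)|$ for every disc $B$.

Apply the lower bound of Lemma \ref{lem:gauss} to the numbers $\ell(g_i)$, and the upper bound to each coordinate of the $g_i$. Since $|dt|_z\le1$ and $|g(B)|\le1$, we obtain
\begin{align*}
|N|\ge|\ell(\theta)|_z&\ge\varepsilon\,|dt|_z\sup_B|g(B)|\,\rho_B^{\,r-1}\\
&\ge\varepsilon\Bigl(|dt|_z\sup_B|g(B)|\,\rho_B\Bigr)^{r-1}\ge\varepsilon\,|\theta|_z^{\,r-1}.
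\end{align*}
By \eqref{eq:theta}, $|\xi|\,|\alpha|_z\le\max(|\theta|_z,|N|)$, and \eqref{eq:goal} follows.
\end{proof}

\section{Main results}\label{sec:main}

\subsection{Every elliptic curve and every order}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For each prime $p\mid n$ fix a $p$-adic place, with Hodge--Tate vector $\xi_p$. Each $\xi_p$ is proportional to at most one line of $\Lambda\otimes\Q$. So we can choose a basis $g_0,g_1$ of $\Lambda$ such that none of $g_0$, $g_1$, $g_0+g_1$ is proportional to any $\xi_p$. For example, take $(1,l)$ and $(1,l+1)$ with $l$ large.

Consider the surfaces $S_{a,b}$ for this basis. In Theorem \ref{thm:estimate} use the lifts $g_0$, $g_1$, $-g_0-g_1$. For each $p\mid n$, the number $\varepsilon$ is then positive and independent of $a,b$. If $p^e$ divides $\gcd(a,b)$, with $e\geq 1$, we get
\[
|\nu(S_{a,b})|^2\le\varepsilon^{-1}|\xi_p|^{-2}|p|^e .
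\]
Thus $v_p(\nu(S_{a,b}))$ tends to infinity with $v_p(\gcd(a,b))$.

Start from $S_{1,1}=E\times\PP^1$, where $\nu=1$. Given $p\mid n$, multiply $a$ and $b$ alternately by $p$. By Lemma \ref{lem:basic}(2), each step multiplies $\nu$ by $1$ or by $p$. Since $v_p(\nu)$ is unbounded, we can stop when it equals $v_p(n)$. Treating the primes dividing $n$ in turn, we reach a surface with $\nu(S_{a,b})=n$. Its other properties were checked in Example \ref{ex:fermat}.

Finally, let $n=p$ be an odd prime. If the line spanned by $\xi_p$ reduces to a line of $\Lambda/p\Lambda$, choose the basis so that $g_0-g_1$ spans that line. Otherwise take any basis. In both cases $\varepsilon=1$ for $S_{p,p}$. Theorem \ref{thm:estimate} and Proposition \ref{prop:HT}(1) give
\[
2\,v_p(\nu(S_{p,p}))\ge1-\frac{2p}{p^2-1}>0 .
\]
So $\nu(S_{p,p})=p$ by \eqref{eq:index}. For $p=3$ this surface is bielliptic of type $6$.
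\end{proof}

\begin{example}
Let $\Lambda=\Z[i]$. Multiplication by $i$ has no eigenline in $\Lambda/3\Lambda$, so $\nu(S_{3,3})=3$ for every basis. In this case $E\times S_{3,3}$ is an \'etale quotient of a product of three elliptic curves with complex multiplication.
\end{example}

\subsection{Arbitrary surfaces with a given Albanese curve}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Choose a model of $E$ over $k_0=\Q(j(E))$. The image of $\Aut(\C/k_0)$ in $\mathrm{GL}(\Lambda\otimes\widehat\Z)$ contains the principal congruence subgroup of $\mathrm{SL}(\Lambda\otimes\widehat\Z)$ of some level $M$. This is Serre's open image theorem \cite{Ser} if $j(E)$ is algebraic, and is classical otherwise \cite[Chapter 6]{Shi}. Put $M'=M\cdot(2^{m+1})!$.

By \S\ref{subsec:structure} we may assume that $S$ is of class (I). Let $p$ divide $N_S$, and let $N$ be the $p$-part of $N_S$. By Lemma \ref{lem:torsion}, $r\le m+1$. Choose a $p$-adic place and a basis of $\Lambda$ in which $\xi$ is proportional to $(\tau,1)$ with $|\tau|\le1$. By Proposition \ref{prop:HT}(3), a change of place makes $\xi$ proportional to any one of the vectors
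\[
(\tau+lM,\,1),\qquad0\le l\le2^{m+1}.
\]
Their mutual distances are at least $|M'|$. So each of the at most $2^{m+1}$ non-zero partial sums of the $g_i$ is at distance less than $|M'|$ from at most one of them. Hence $\varepsilon\ge|M'|$ for some place. Theorem \ref{thm:estimate}, applied to $\psi=\nu(S)$, now yields
\[
v_p(N_S)\le m\,v_p(\nu(S))+v_p(M')+\Bigl\lfloor\frac{mp}{p^2-1}\Bigr\rfloor .
\]
The last two terms do not depend on $S$ and vanish for large $p$. Together with \eqref{eq:index}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
If $E$ has complex multiplication, take $\Sigma(E)$ as in the statement. Otherwise take the primes dividing $6\,c(E,2)$ and, if $j(E)$ is algebraic, those dividing its denominator. For $p\notin\Sigma(E)$, every embedding $\overline\Q\to\overline\Q_p$ then extends to a place at which $E$ has good reduction.

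If $J(S)+p\End(E)=\End(E)$, then $p$ is invertible in the finite ring $\End(E)/I(S)$, so $p\nmid\nu(S)$. It remains to show that $p\nmid\nu(S)$ forces $p$ to split and $J(S)+p\End(E)=\End(E)$. We may assume that $S$ is of class (I) or (II). Since $H_1(S,\Z)\cong\Z^2$, Lemma \ref{lem:torsion} gives $r_l\le3$ and $s_l\le1$ for every prime $l$.

\smallskip\noindent\emph{Step 1. In class \textup{(II)}, $p$ divides $\nu(S)$.}
Let $T\subset G$ be the subgroup acting on $D$ by translations. The quotient $G/T$ is cyclic of order $n\in\{2,3,4,6\}$, and $n\ne2$ because $r_2\le3$. A generator acts on the elliptic curve $F=D/T$ as a primitive $n$-th root of unity $\zeta$. Stabilizers of points of $C$ act freely on $D$, so they lie in $T$. Hence $E'=C/T\to E$ is \'etale of degree $n$. Since $\ind(S)$ divides $|G|$ and $p\ge5$, the prime $p$ divides $|T|$.

The group $T$ is a quotient of the $\Z[\zeta]$-module $H_1(F,\Z)$. We choose a non-zero $\chi\colon T\to\F_p$, and a place of good reduction for $E$, such that the Hodge--Tate vector of $F$ satisfies $|\chi(\xi_F)|<1$. This condition does not depend on the lift of $\chi$ to $\Z_p$. If $p$ is inert in $\Z[\zeta]$, then $F$ is supersingular and any choice works. If $p$ splits, choose $\chi$ with $\chi\circ\zeta=a\chi$ for some $a\in\Z$, and a place with $|\zeta-a|=1$. Proposition \ref{prop:HT}(2) then gives $\chi(\xi_F)\equiv0\bmod p$.

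Let $h\in\C(E')^*$ define the $\mu_p$-cover obtained from $C\to E'$ and $\chi$. Its divisor is non-zero modulo $p$. For otherwise this cover would be \'etale, and its class would be invariant under translations of $E'$. That would give $\chi\circ\zeta=\chi$, which is impossible because $\zeta-1$ is prime to $p$. As $s_p\le1$, the divisor of $h$ is supported modulo $p$ on one fibre of $E'\to E$. The points of this fibre have distinct reductions, since $p\nmid n$. So the reduction of a suitable multiple of $h$ is not a $p$-th power, and $|\dlog h|_{z_{E'}}=1$.

Let $Z$ be a test curve. Replacing it by a component of $Z\times_EE'$ multiplies $f_*g^*$ by a divisor of $n$. We may thus assume that $Z$ maps to $(C\times D)/T$, and so has maps $f'\colon Z\to E'$ and $v\colon Z\to F$. The pull-backs to $Z$ of the $T$-covers $C\to E'$ and $D\to F$ agree generically. By \eqref{eq:HT} for $F$,
\[
f'^*\dlog h\equiv\chi(\xi_F)\,v^*\omega_F\mod p .
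\]
Hence $|f'^*\dlog h|_z<1$ at every divisorial point $z$. The form $\omega$ pulls back to a unit multiple of $\omega_{E'}$, so \eqref{eq:isometry} shows that $|f^*\omega|_z<1$. By Theorem \ref{thm:obstruction}, $|\psi|<1$ for all $\psi\in I(S)$.

\smallskip\noindent\emph{Step 2. In class \textup{(I)}, $p$ divides $\nu(S)$ unless $E$ has complex multiplication and $p$ splits.}
If $\End(E)=\Z$, this follows from Theorem \ref{thm:bound} with $m=2$. Otherwise $R=\End(E)\otimes\Z_p$ is a discrete valuation ring, and $\Lambda_p=Re$ for some $e$. Let $\ell$ be a linear form of norm $1$ that kills $\xi$. By Proposition \ref{prop:HT}(2), $\ell(\psi e)=\bar\psi\,\ell(e)$ for $\psi\in R$. It follows that $|\ell(e)|=1$, and that $|\ell(x)|\ge|p|^{1/2}$ for all $x\in\Lambda\setminus p\Lambda$.

Apply Theorem \ref{thm:estimate} with $N=p$. Here $r=3$, the non-zero partial sums are the $\pm g_i$, and so $\varepsilon\ge|p|^{1/2}$. Since $p\ge5$,
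\[
2\,v_p(\nu(S))\ge\frac12-\frac{2p}{p^2-1}>0 .
\]

\smallskip\noindent\emph{Step 3. In class \textup{(I)}, if $p$ splits and $p\nmid\nu(S)$, then $J(S)$ lies in no prime $\mathfrak p$ above $p$.}
Choose a place inducing $\mathfrak p$. The reduction of $E$ is ordinary. By Proposition \ref{prop:HT}, $\xi=ce$ with $|c|=1$, where $e\in\Lambda_p$ generates the $\mathfrak p$-adic part of $\Lambda_p$. Since $|\nu(S)|=1$, some test curve $Z$ has $|f_*g^*|=1$. If $Z$ maps to a fibre of $t$, then $f_*g^*$ factors through that fibre and lies in $J(S)$, and we are done. So assume that $t$ is non-constant on $Z$. By Theorem \ref{thm:obstruction}, the form $\alpha=cf^*\omega$ has $|\alpha|_z=1$ at some $z$.

Exactly three branch points have order divisible by $p$. Place them at $0,1,\infty$ so that the $p$-parts of their orders satisfy $N_0\le N_1=N_\infty$. By Lemma \ref{lem:torsion}, their monodromies in $G\otimes\Z_p$ lift to $g_0$, $g_1$, $-g_0-g_1$, where $g_0,g_1$ is a basis of $\Lambda_p$ and $\Lambda'_p=\langle N_0g_0,N_1g_1\rangle$. Write $e=c_0g_0+c_1g_1$. Then \eqref{eq:HT} gives
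\[
\dlog t\equiv c_0\alpha\bmod N_0,\qquad\dlog(1-t)\equiv c_1\alpha\bmod N_1 .
\]

We claim that $e\in\Lambda^{(i)}\otimes\Z_p$ for some $i\in\{0,1,\infty\}$. If not, then $|c_1|>|N_1|$, $|c_0|>|N_0|$ and $|c_0-c_1|>|N_0|$. Consequently
\[
w:=\frac t{t-1}=\frac{\dlog(1-t)}{\dlog t}=\frac{c_1}{c_0}(1+y),\qquad
|y|_z\le\max\Bigl(\frac{|N_0|}{|c_0|},\frac{|N_1|}{|c_1|}\Bigr)<1 .
\]
On the other hand, $\dlog w\equiv(c_0-c_1)\alpha\bmod N_0$. By \eqref{eq:dlog},
\[
|c_0-c_1|=|\dlog w|_z\le|y|_z<1 .
\]
As $e$ is primitive, both $c_0$ and $c_1$ are then units. So $|c_0-c_1|\le|y|_z\le|N_0|$, a contradiction. This proves the claim.

Now choose $\psi\in\End(E)\setminus\mathfrak p$ divisible by a high power of $\bar{\mathfrak p}$ and by the prime-to-$p$ part of $|G|$. By the claim, $\psi\Lambda\subset\Lambda^{(i)}$. So $\psi$ lifts to a morphism $E\to\C/\Lambda^{(i)}\subset S$, and $\psi\in J(S)$.
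\end{proof}

\subsection{Universal 0-cycles from curves of genus two}
We use the classical gluing of two elliptic curves along their $2$-torsion; see \cite{FK}. Write $E\colon y^2=\prod_{i=1}^3(X-e_i)$. For $\mu\in\C\setminus\{e_1,e_2,e_3\}$, consider
\[
Z_\mu\colon y^2=\prod_i(x^2+\mu-e_i),\qquad E_\mu\colon Y^2=(X-\mu)\prod_i(X-e_i).
\]
The formulas $X=x^2+\mu$ and $Y=xy$ define double covers $f\colon Z_\mu\to E$ and $f_\mu\colon Z_\mu\to E_\mu$, with $f_*f_\mu^*=0$. Call $\mu$ \emph{special} if some isogeny $\beta\colon\Pic^0(E)\to\Pic^0(E_\mu)$ sends each class $[(e_i,0)-(e_j,0)]$ to the class of the same name.

\begin{lemma}\label{lem:special}
If $\mu$ is special and $f$ factors through $\phi_S\colon S\to E$, then $S$ admits a universal $0$-cycle.
\end{lemma}

\begin{proof}
The divisors $f^*(e_i,0)$ and $f_\mu^*(e_i,0)$ are equal. So $f^*+f_\mu^*\beta$ kills $E[2]$, and equals $2\sigma$ for some $\sigma\colon E\to\Pic^0(Z_\mu)$. Applying $f_*$ gives $f_*\sigma=1$. The homomorphism $\sigma$ is induced by a divisor on $E\times Z_\mu$, whose image in $E\times S$ is a universal $0$-cycle.
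\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(1) Let $C\to E$ be the \'etale $(\Z/2)^2$-cover given by the square roots of $X-e_1$ and $X-e_2$. Let $D_\mu\to\PP^1$ be the cover given by the square roots of $x^2+\mu-e_1$ and $x^2+\mu-e_2$. Then $D_\mu$ has genus one, and $S_\mu=(C\times D_\mu)/(\Z/2)^2$ is bielliptic of type $2$. The two covers have the same pull-back to $Z_\mu$, so $f$ lifts to $S_\mu$.

The cross-ratio of $(e_1,e_2,e_3,\mu)$ identifies $\PP^1\setminus\{e_1,e_2,e_3\}$ with the quotient of the upper half-plane by $\Gamma(2)$. Let $\tau$ represent $\mu=\infty$, which corresponds to $E$. The points $(a\tau+2b)/d$, with $b\in\Z$ and $a,d$ odd and positive, are dense. They are related to $\tau$ by isogenies preserving the level structure. So the special values of $\mu$ are dense, and Lemma \ref{lem:special} applies.

(2) Take $(e_1,e_2,e_3)=(0,-\kappa,-1/\kappa)$ and $\mu=1$, where $\kappa\ne0,\pm1$. Put $T_i=(e_i,0)$. Translation by $T_1$ sends $X$ to $1/X$. So the branch points $\pm P$ of $f$, which have $X=1$, satisfy $2P=T_1$. Write $f^*(\pm P)=2Q_\pm$. The divisor of $x$ gives $Q_++Q_-\sim f^*(0)$, whence $Q_+-Q_-\sim f^*((P)-(0))$.

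Let $t$ be the pull-back to $Z_1$ of the function $X(\,\cdot+P)/e_2$ on $E$. Then
\[
\operatorname{div}(t)=4(Q_+-Q_-),\qquad\operatorname{div}(1-t)=2f^*\bigl((T_2-P)-(-P)\bigr).
\]
Thus the cover of $Z_1$ given by $\sqrt[4]{t}$ and $\sqrt{1-t}$ is pulled back from the connected \'etale $(\mu_4\times\mu_2)$-cover of $E$ defined by $P$ and $T_2$. So $f$ lifts to $S_{4,2}$, for a suitable basis of $\Lambda$.

It remains to choose $\kappa$. The map $X\mapsto\kappa(\kappa X+1)/(X+\kappa)$ sends $e_3,e_1,e_2,\infty,1$ to $0,1,\infty,\kappa^2,\kappa$. So $E$ and $E_1$, with their labelled $2$-torsion, have Legendre parameters $\kappa^2$ and $\kappa$. The modular function $\lambda$ has an expansion $\lambda(q)=16qU(q)$ with $U\in1+q\Z[[q]]$, where $q=e^{\pi i\tau}$. The pair $(\lambda(q),\lambda(q^3))$ satisfies the modular equation that expresses the existence of a $3$-isogeny preserving the level structure. This identity of power series remains valid for $q\in2\Z_2$.

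For $q\ne0$, the equation $\lambda(q^3)=\lambda(q)^2$ reads $q=16\,U(q)^2/U(q^3)$. By the contraction principle it has a solution in $16\Z_2^*$. Put $\kappa=\lambda(q)$, viewed in $\C$ through a $2$-adic place. Then $\mu=1$ is special. Moreover $v_2(\kappa)=8$, so $v_2(j(E))=-24$. Hence $j(E)$ is not an algebraic integer, and $E$ has no complex multiplication.
\end{proof}

\subsection{Arbitrary algebraically closed fields}

\begin{proof}[Proof of Theorem \ref{thm:fields}]
In characteristic zero, embed the algebraic closure of $\Q(j(E))$ in $\C$, and apply Theorem \ref{thm:main} with Lemmas \ref{lem:basic}(3) and \ref{lem:rep}. Assume now that $k$ has characteristic $p$.

\smallskip\noindent\emph{Step 1. Construction.}
Put $n=2$ if $p$ is odd, and $n=3$ if $p=2$. Choose a supersingular curve $F$ and an invariant differential $\omega_F\ne0$, both defined over $\overline\F_p$. The curve $F$ has an automorphism of order $n$ that multiplies $\omega_F$ by a primitive $n$-th root of unity $\zeta$. The Cartier operator kills $\omega_F$, so $\omega_F=dh_F$ for a rational function $h_F$. We may take $h_F$ in the $\zeta$-eigenspace.

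Let $E'\to E$ be a connected \'etale cyclic cover of degree $n$, with a chosen generator of its group. Its $\zeta$-eigensheaf is a non-trivial line bundle $L$ of degree zero. The section of $L\otimes\cO_E((0))$ does not vanish at $0$. It gives a $\zeta$-eigenfunction $h$ on $E'$ with simple poles exactly along the fibre over $0$.

Put $Y=(E'\times F)/(\Z/n)$. For $s\in k^*$, the diagonal action extends to the field
\[
k(E'\times F)(w),\qquad w^p=h-s\,h_F .
\]
Let $S\to Y$ be a smooth projective model of the fixed field. It is generically purely inseparable of degree $p$, and the displayed field is the function field of $S'=S\times_EE'$. The only relation imposed on the differentials of $k(E'\times F)$ is $dh=s\,\omega_F$. So the invariant differential of $E$ stays non-zero on $S$, and $k(E)^{1/p}\not\subset k(S)$. Hence $k(E)$ is algebraically closed in $k(S)$. By Lemma \ref{lem:rep}, $\Alb(S)=E$ and $\CH_0(S)$ is representable.

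Let $Z$ be a test curve. At the cost of multiplying $f_*g^*$ by a divisor of $n$, we may assume that it maps to $S'$. The resulting maps $f'\colon Z\to E'$ and $v\colon Z\to F$ satisfy
\begin{equation}\label{eq:charp}
d(f'^*h)=s\,v^*\omega_F .
\end{equation}

\smallskip\noindent\emph{Step 2. The case $k\ne\overline\F_p$.}
Choose a transcendence basis $\{\pi\}\sqcup\mathcal B$ of $k$ over $\F_p$, with $\pi=j(E)$ if $j(E)$ is transcendental. Embed $k$ in an algebraic closure $K$ of $\overline{\F_p(\mathcal B)}((\pi))$. Then $E$ and $E'$ have good reduction. Choose $s\in k^*$ with $|s|<|dh|_{z_{E'}}$. By \eqref{eq:charp}, $|f'^*dh|_z\le|s|<|dh|_{z_{E'}}$ at every divisorial point $z$ of $Z_K$. So $|f^*\omega|_z<1$ by \eqref{eq:isometry}. By Theorem \ref{thm:obstruction}, $|\psi|<1$ for all $\psi\in I(S)$, and $1\notin I(S)$.

\smallskip\noindent\emph{Step 3. The case where $E$ is supersingular.}
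Take $s=1$. The polar part of $h$ at one of its poles defines a generator $\eta$ of $H^1(E',\cO_{E'})$. By \eqref{eq:charp}, the form $d(f'^*h)$ is regular. So each polar part of $f'^*h$ is a $p$-th power, and $f'^*\eta$ lies in the image of Frobenius on $H^1(Z,\cO_Z)$. The same is then true of $f^*H^1(E,\cO_E)$.

Frobenius on $H^1(\cO)$ is the $p$-th power operation on the Lie algebra of $\Pic^0$; see \cite[\S15]{Mum}. It therefore commutes with the tangent map of $g_*\colon\Pic^0(Z)\to\Pic^0(E)$. It vanishes on $H^1(E,\cO_E)$, because $E$ is supersingular. So $g_*f^*$, which is the dual of $f_*g^*$, has zero tangent map. By additivity this holds for the dual of every element of $I(S)$, and again $1\notin I(S)$.
\end{proof}

\subsection{Counterexamples to the integral Hodge conjecture}

\begin{proof}[Proof of Corollary \ref{cor:hodge}]
Let $S$ be as in Theorem \ref{thm:main}. By the K\"unneth formula, $E\times S$ has torsion-free cohomology and
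\[
H^4(E\times S,\Z)=H^4(S)\oplus\bigl(H^1(E)\otimes H^3(S)\bigr)\oplus\bigl(H^2(E)\otimes H^2(S)\bigr).
\]
The two outer summands are algebraic, since $p_g(S)=0$. The middle one is $\Hom(H_1(E),H_1(S))=\End(\Lambda)$, and its Hodge classes form $\End(E)$. The middle component of the class of a cycle $\Gamma$ is $\psi_\Gamma$. Hence the group of integral Hodge classes of degree $4$ modulo algebraic classes is $\End(E)/I(S)$. The identity has order $\nu(S)=n$ in this group. For $n=3$ the surface is bielliptic of type $6$, so $3K_{E\times S}=0$.
\end{proof}

\end{document}
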